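\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\W}{\mathcal W}
\newcommand{\HH}{\mathcal H}
\newcommand{\sd}{\mathrm{sd}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\tr}{tr}

\title[Volume-preserving crystalline motion]{Volume-preserving crystalline motion in every dimension: convergence to Wulff shapes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the long-time behaviour of the volume-preserving crystalline curvature flow in every dimension. The surface tension is an arbitrary norm and the initial datum is an arbitrary bounded set of finite perimeter. We prove that every flat flow approaches a union of a fixed number of equal Wulff shapes, in $L^1$ and up to translations of the single shapes. For crystalline surface tensions and general data, convergence was known only in the plane. The proof rests on a compactness form of Alexandrov's theorem which requires the curvature to be almost constant only in $L^1$, assumes no mean convexity, and does not depend on the ellipticity of the surface tension. We also treat minimizing movements on the cubic lattice with a conserved number of particles. When the time step is large compared with the lattice spacing, they stop close to a union of equal cubes.
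\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A crystal which lowers its surface energy at constant volume is expected to settle into one or several copies of its equilibrium shape. Given a norm $\phi$ on $\R^n$, the energy of a set $E$ is $P(E)=\int_{\partial^*E}\phi(\nu)\,d\HH^{n-1}$, and the equilibrium shape is the Wulff shape $W$, the unit ball of the dual norm. The motion is formally governed by
\begin{equation}\label{eq:law}
V=\psi(\nu)\bigl(\lambda(t)-H\bigr),
\end{equation}
where $H$ is the curvature associated with $\phi$, $\psi$ is a mobility, and the multiplier $\lambda(t)$ keeps the volume equal to a constant $m$. The surface tension is called crystalline when $W$ is a polytope, as happens for ferromagnetic lattice systems with interactions of finite range. Global weak solutions, called flat flows, are obtained as limits of the minimizing movements of \cite{ATW,LS}, in the form given to them in \cite{MSS}. The question studied here is whether every flat flow tends to a union of equal Wulff shapes.

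For convex data, convergence was proved in \cite{Hu,An} for smooth surface tensions and in \cite{BCCN} for crystalline ones. Global crystalline flows with a reflection property were constructed in \cite{KKP}. For general data and the Euclidean perimeter, Julin and Niinikoski \cite{JN} proved convergence up to translations when $n\le3$. Exponential rates and eventual regularity in these dimensions followed in \cite{JMPS,JMOS,AJJ}. In the plane, smooth anisotropies are treated in \cite{KK}, and E.~Kim \cite{Kim} has recently obtained exponential convergence of crystalline flat flows. To our knowledge the crystalline problem for general data was open in every dimension $n\ge3$.

There are two obstacles, and both concern the stability of Alexandrov's theorem. The dissipation controls $H-\lambda$ only in $L^2$, whereas \cite{JN} needs $L^{n-1}$, and the results of \cite{CM,DMMN,Po} involve pointwise bounds on the curvature or further geometric information. Moreover a crystalline norm has no ellipticity. The theorem of Delgadino, Maggi, Mihaila and Neumayer \cite{DMMN}, which is the closest to ours, applies to mean convex sets whose deficit vanishes faster than the ellipticity degenerates.

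A conservation constraint also appears in the analysis by Cicalese, Fusco and Savar\'e \cite{CFS2} of planar lattice octagons which are partially covered by a conserved amount of surfactant (see also \cite{CFS1}). There, a minimizer is tested by displacing a part of its boundary and then putting the conserved quantity back, if necessary in an incomplete layer. In their intermediate stage all sides turn out to be coupled through one multiplier. We use such an incomplete layer to restore the volume on the lattice (Lemma~\ref{lem:layer}). A second feature of their model has a counterpart here: a fixed mass is spread on the interface with a density that cannot exceed a given value. Our results are the following.\\

\noindent{\bf Almost critical sets.} Let $\phi_j\to\phi$ be smooth norms, and let $\Omega_j$ be smooth sets with volume tending to $m$ and bounded perimeter. In Theorem~\ref{thm:alex} we show that
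\[
\int_{\partial\Omega_j}|H_j-\lambda_j|\,d\HH^{n-1}\to0
\]
forces $\Omega_j$ to approach unions of equal Wulff shapes. The proof uses the integral identities of Reilly and Ros \cite{Re,Ros} and the $P$-function of Weinberger \cite{We}, whose quasilinear and anisotropic versions are in \cite{FGK,CS}. We apply them to a torsion problem whose flux saturates. This flux spreads the volume on the boundary with bounded density, so a region with bad curvature and small area receives little mass. Rigidity is then obtained from derivatives along the flux alone, and in this direction the equation never degenerates.\\

\noindent{\bf Flat flows.} In Theorem~\ref{thm:flow} we prove that for every $n\ge2$, every norm $\phi$ and every flat flow there is an integer $N$ such that
\[
\lim_{t\to\infty}\ \inf\Bigl|E(t)\,\triangle\bigcup_{i=1}^N(x_i+R_NW)\Bigr|=0,\qquad N\,|R_NW|=m.
\]
The infimum runs over the centres for which the shapes have disjoint interiors.\\

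\noindent{\bf Pinned lattice states.} Lattice minimizing movements were introduced in \cite{BGN}, and Cicalese and Kubin \cite{CK} studied them with conserved area for planar rectangles. In Theorem~\ref{thm:lattice} we allow every initial set and every dimension. The motion stops after finitely many steps, and the final state is close to a union of equal cubes if the ratio between lattice spacing and time step is small.\\

We obtain no rate of convergence, and we do not exclude that the centres drift. In these two respects the planar result of \cite{Kim} is stronger. We also make no claim about sets of finite perimeter which are critical only under smooth deformations, the subject of \cite{DM} in the Euclidean case.

Section~\ref{sec:form} contains the definitions and the estimates for one step of the scheme. Section~\ref{sec:smooth} deals with smooth almost critical sets, Section~\ref{sec:flow} with flat flows, and Section~\ref{sec:lattice} with the lattice.

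\section{Formulation of the problem and preliminary results}\label{sec:form}

\subsection{Notation}
We fix $n\ge2$, two norms $\phi$ and $\|\cdot\|$ on $\R^n$, and two numbers $m,P_0>0$. The positive constants $c,C$ depend only on these data, unless stated otherwise. We write $\phi^\circ$ for the dual norm and set
\[
W=\{\phi^\circ\le1\},\qquad \mu_E=\phi(\nu)\,\HH^{n-1}|_{\partial^*E},\qquad P(E)=\mu_E(\R^n).
\]
The Wulff inequality reads $P(E)\ge n|W|^{1/n}|E|^{(n-1)/n}$. We let
\[
R_N=\Bigl(\frac m{N|W|}\Bigr)^{1/n},\qquad p_N=NP(R_NW)=N^{1/n}p_1,
\]
and we denote by $\W_N$ the family of unions of $N$ translates of $R_NW$ with disjoint interiors. A \emph{cutoff} for $U\in\W_N$ is a $1$-Lipschitz function $\zeta:\R^n\to[0,1]$ which equals $1$ on $U$ and vanishes at distance larger than $3$ from $U$.

A norm is \emph{smooth} if it is $C^\infty$ away from the origin and its square has positive definite Hessian there. Every norm is a limit of smooth ones. If $\phi$ is smooth, the first variation of $P$ along a field $X$ is
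\[
\mathcal V_E(X)=\int_{\partial^*E}\bigl(\phi(\nu)\dv X-\nu\cdot(\nabla X)\nabla\phi(\nu)\bigr)\,d\HH^{n-1}.
\]
The integrand is bounded by $C|\nabla X|$, and equals $(n-1)\phi(\nu)$ where $\nabla X$ is the identity. For a smooth set, $\mathcal V_E(X)=\int_{\partial E}H\,X\cdot\nu$ with $H=\dv_{\partial E}\nabla\phi(\nu)$. The symbols $\tilde P,\tilde\mu,P_j,\mu_j,H_j$ refer to norms $\tilde\phi,\phi_j$ in place of $\phi$.

\subsection{Setting of the problem}
Let $d_E$ be the distance from $\partial E$ in the norm $\|\cdot\|$, whose dual is the mobility in \eqref{eq:law}. Let $\sd_E$ equal $-d_E$ in $E$ and $d_E$ elsewhere. The dissipation is
\[
D(F,E)=\int_{F\triangle E}d_E=\int_F\sd_E-\int_E\sd_E .
\]

\begin{definition}\label{def:flow}
Let $E_0$ be a bounded set of finite perimeter with $|E_0|=m$. For small $h>0$ let $E_{k+1}$ be a minimizer of
\[
F\mapsto P(F)+\frac1hD(F,E_k)+\frac1{\sqrt h}\bigl||F|-m\bigr|,
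\]
taken in the open representative of Lemma~\ref{lem:step}, and set $E^h(t)=E_{\lfloor t/h\rfloor}$. A family $(E(t))_{t>0}$ is a \emph{flat flow} if, along some sequence $h_j\to0$, $E^{h_j}(t)\to E(t)$ in $L^1$ for every $t>0$.
\end{definition}

\begin{definition}\label{def:stat}
A bounded set $E$ is \emph{$(h,\eta)$-stationary} if every bounded set $F$ with $|F|=|E|$ satisfies
\[
P(E)\le P(F)+\frac1hD(F,E)+\eta|F\triangle E|+\eta h .
\]
\end{definition}

\subsection{Preliminary results}
Summing the relative isoperimetric inequality over the cubes $Q$ of a unit grid gives
\begin{equation}\label{eq:conc}
|A|\le C\sup_Q|A\cap Q|^{1/n}\,\bigl(P(A)+|A|\bigr).
\end{equation}
By repeatedly selecting a cube with almost maximal remaining mass, one obtains the following standard form of concentration-compactness.

\begin{lemma}\label{lem:prof}
Let $\Omega_j$ have bounded perimeters and $|\Omega_j|\to m$. Along a subsequence there are at most countably many sets $E^i$ of positive measure and points $x^i_j$ such that $\Omega_j-x^i_j\to E^i$ in $L^1_{\rm loc}$, $|x_j^i-x_j^l|\to\infty$ for $i\ne l$, and $\sum_i|E^i|=m$.
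\end{lemma}

The next lemma restores the volume of a competitor. A field of this kind is used in \cite{LSw}.

\begin{lemma}\label{lem:vol}
Let $m/4\le|F|\le4m$ and $P(F)\le C$. There is a smooth field $X$ with $\|X\|_{C^1}\le C$ and $\int_F\dv X\ge m/8$, whose flow $\Phi_t$ has the following property. If $|G\triangle F|\le c$ and $|v-|G||\le c$, there is $t$ with $|t|\le C|v-|G||$ such that $G'=\Phi_t(G)$ has volume $v$ and satisfies
\begin{gather*}
P(G')\le(1+C|t|)P(G),\qquad |G'\triangle F|\le C(|t|+|G\triangle F|),\\
D(G',E)\le(1+C|t|)D(G,E)+C|t|\,|G\triangle E|+Ct^2P(E)\quad\text{for every bounded }E.
\end{gather*}
\end{lemma}

\begin{proof}
Let $\omega$ be a mollification of $\chi_F$, at a fixed scale so small that $\|\omega-\chi_F\|_1\le m/8$. Let $X$ be the gradient of its Newtonian potential, so that $\dv X=\omega$. Since $\omega$ and $\nabla\omega$ are bounded in $L^1\cap L^\infty$, we have $\|X\|_{C^1}\le C$.

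For every set $A$ and $|t|\le1$ we have $P(\Phi_tA)\le(1+C|t|)P(A)$ and $|\Phi_tA\triangle A|\le C|t|P(A)$. This gives the first two estimates. It also gives $\frac d{dt}|\Phi_tG|=\int_{\Phi_tG}\omega\ge m/16$ for small $t$, which yields the required $t$. Finally $G'\triangle E\subset\Phi_t(G\triangle E)\cup(\Phi_tE\triangle E)$, and $d_E\le C|t|$ on the last set.
\end{proof}

We now consider one minimization step. Properties (i) and (ii) below are adapted from \cite{LS,MSS}.

\begin{lemma}\label{lem:step}
There is $K_0$ with the following property. Let $\phi/2\le\tilde\phi\le2\phi$ be a norm, $h\in(0,1]$, $a\in\{1,2\}$, $\|g\|_\infty\le1$ and $K\ge\max\{K_0,h^{-1/2}\}$. Let $E$ be bounded, with $|E|,v\in[m/2,2m]$ and $\tilde P(E)+K||E|-v|\le2P_0$. Then
\begin{equation}\label{eq:step}
\tilde P(F)+\frac ahD(F,E)+\int_Fg+K\bigl||F|-v\bigr|
\end{equation}
has a minimizer. Every minimizer $F$ satisfies $P(F)+D(F,E)/h\le C$ and has a bounded open representative for which the following hold.
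\begin{itemize}
\item[(i)] $\tilde P(F)\le\tilde P(F')+CK|F\triangle F'|$ whenever $F\triangle F'$ lies in a ball of radius $1/K$. For $x\in\partial F$ and $r\le c/K$,
\[
\min\{|B_r(x)\cap F|,|B_r(x)\setminus F|\}\ge cr^n,\qquad cr^{n-1}\le\mu_F(B_r(x))\le Cr^{n-1}.
\]
\item[(ii)] If $\ell\le c/K$, then $|\{d_F<\ell\}|\le C\ell$ and $\int d_E\,d\mu_F\le C(\ell+D(F,E)/\ell)$.
\item[(iii)] If $K=K_0/h$, then $|F|=v$.
\item[(iv)] $\sup_Fx\cdot e\le\sup_Ex\cdot e+C(h+|F\triangle E|)$ for every unit vector $e$.
\item[(v)] If $|F\triangle E|\le c$ and $\zeta:\R^n\to[0,1]$ is $1$-Lipschitz, then
\[
\int\zeta\,d\tilde\mu_F\le\int\zeta\,d\tilde\mu_E+C\Bigl(|F\triangle E|+\frac{D(F,E)+|F\triangle E|^2}h\Bigr).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Existence follows by the direct method, since $d_E\to\infty$ at infinity. Comparison with $E$ gives $\tilde P(F)+D(F,E)/h+(K-1)||F|-v|\le C$. Hence Lemma~\ref{lem:vol} applies to $F$ if $K_0$ is large. Its proof applies to $\tilde P$ as well.

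{\it First step.} Let $x$ be in the support of $\mu_F$, and suppose that $\ell=d_E(x)\ge4(K+1)h$. If $x\notin E$, comparison with $F\setminus B_r(x)$ gives, for almost every $r\le c\ell$,
\[
\tilde\mu_F(B_r(x))+\frac\ell{4h}|F\cap B_r(x)|\le C\HH^{n-1}(F\cap\partial B_r(x)).
\]
The isoperimetric inequality then yields $|F\cap B_r(x)|\ge cr^n$, and therefore $\ell^2\le Ch$. If $x\in E$ we use $F\cup B_r(x)$ instead. Thus $d_E\le CKh$ on the support of $\mu_F$, which proves that $F$ is bounded and gives the first claim in (i). The density estimates follow from it by the usual comparison with balls (see \cite[Chapter~21]{Ma}), which uses only that $\tilde\phi$ is comparable with the Euclidean norm.

The first bound in (ii) follows by a covering argument. For the second, cover $\partial F\cap\{d_E>\ell\}$ by balls of radius $c\ell$ with bounded overlap, centred on this set. Each ball lies on one side of $\partial E$, and $d_E$ varies on it by a bounded factor. Moreover it contains a volume at least $c\ell^n$ of $F\triangle E$ and a perimeter at most $C\ell^{n-1}$ of $F$.

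{\it Second step.} Suppose that $|F|\neq v$, and use Lemma~\ref{lem:vol} with $G=F$ to move the volume towards $v$ by a small amount $b$. The penalty decreases by $Kb$, while the other terms increase by at most $Cb/h$. This proves (iii).

For (iv), suppose that $s=\sup_Fx\cdot e-\sup_Ex\cdot e>0$. Let $G$ be obtained from $F$ by cutting off a thin cap of volume $b$ with a hyperplane normal to $e$. Then $\tilde P(G)\le\tilde P(F)$ and $D(G,E)\le D(F,E)-csb$. Restoring the volume $|F|$ and using minimality, we get
\[
csb\le Cb\bigl(h+D(F,E)+|F\triangle E|+b\bigr),
\]
and we let $b\to0$.

For (v), the coarea formula gives a superlevel set $G$ of $\zeta\chi_E+(1-\zeta)\chi_F$ such that $E\cap F\subset G\subset E\cup F$ and
\[
\tilde P(G)\le\int\zeta\,d\tilde\mu_E+\int(1-\zeta)\,d\tilde\mu_F+C|F\triangle E|.
\]
We restore the volume $|F|$, with $|t|\le C|F\triangle E|$, and compare the resulting set with $F$.
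\end{proof}

We shall use one result from regularity theory.

\begin{theorem}[\cite{SSA}; see \cite{DPM} for almost minimizers]\label{thm:reg}
If $\tilde\phi$ is smooth and $F$ has the almost minimality property in Lemma~\ref{lem:step}{\rm(i)}, then $\partial F$ is a $C^{1,\alpha}$ hypersurface outside a closed set $\Sigma$ with $\HH^{n-2}(\Sigma)=0$.
\end{theorem}

\section{Almost critical sets for smooth surface tensions}\label{sec:smooth}

\subsection{A torsion function with bounded flux}
In this subsection $\phi$ is smooth, $\Omega$ is a bounded open set with smooth boundary, and $M\ge\frac2n(|\Omega|/|W|)^{1/n}$. For $\kappa\in(0,1)$ we choose a smooth function $f$ with
\[
f(s)=s\ \text{ on }[0,M],\qquad \kappa\le f'\le1,\qquad f'=\kappa\ \text{ on }[2M,\infty).
\]
Set $\mathcal G(p)=\int_0^{\phi(p)}f$. Away from the origin, $\nabla^2\mathcal G=f'\,\nabla\phi\otimes\nabla\phi+f\,\nabla^2\phi$ is bounded and uniformly positive definite. Let $u\ge0$ be the minimizer of $\int_\Omega\mathcal G(\nabla u)-u$ in $H^1_0(\Omega)$, and define
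\[
Z=\nabla\mathcal G(\nabla u),\qquad q=\phi^\circ(Z)=f(\phi(\nabla u)),\qquad \Pi=\int_0^qf^{-1}+\frac un .
\]
Then $\dv Z=-1$ in $\Omega$. We extend $u$ and $Z$ by zero.

\begin{lemma}\label{lem:flux}
We have $u\le2nM^2$. If $\kappa$ is small enough, depending on $\Omega$, $\phi$ and $M$, then $q\le4M$ in $\overline\Omega$. Moreover
\begin{equation}\label{eq:div}
\dv Z=-\chi_\Omega+q\,\mu_\Omega\quad\text{in }\R^n.
\end{equation}
\end{lemma}

\begin{proof}
{\it First step.} Let $A_k=\{u>k\}$ and $y(k)=\int(u-k)^+$. We test the equation with $(u-k)^+$, and use $sf(s)\ge Ms-M^2$ and the anisotropic Sobolev inequality:
\[
M\int_{A_k}\phi(\nabla u)-M^2|A_k|\le y(k)\le\frac1n\Bigl(\frac{|A_k|}{|W|}\Bigr)^{1/n}\int_{A_k}\phi(\nabla u)\le\frac M2\int_{A_k}\phi(\nabla u).
\]
Hence $y\le\frac{2M}n|W|^{-1/n}(-y')^{1+1/n}$. Integration gives $\sup u\le\frac{2(n+1)}nM(|\Omega|/|W|)^{1/n}\le2nM^2$.

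By difference quotients $u\in W^{2,2}_{\rm loc}(\Omega)$. By \cite{Li}, bounded solutions of uniformly elliptic equations of this form with zero boundary data belong to $C^{1,\alpha}(\overline\Omega)$. By Schauder theory, $u$ is smooth up to the boundary wherever $\nabla u\ne0$. For small $r$ the function $(r^2-\phi^\circ(x-x_0)^2)/2n$ solves the equation in $x_0+rW$. Comparing with it in interior tangent Wulff shapes, we see that $\nabla u\neq0$ on $\partial\Omega$. Thus $Z=-q\nabla\phi(\nu)$ on $\partial\Omega$, and \eqref{eq:div} follows.

{\it Second step.} Let $d$ be the $\phi^\circ$-distance from $\R^n\setminus\Omega$. Choose $L$ so large that $d$ is smooth in the collar $\Omega\cap\{d\le M/L\}$ and $L\ge1+4M|\dv\nabla\phi(\nabla d)|$ there. Define $b$ on $[0,M/L]$ by $b(0)=0$ and $f(b'(r))=4M-Lr$. In the collar,
\[
\dv\nabla\mathcal G\bigl(\nabla(b\circ d)\bigr)=-L+(4M-Ld)\dv\nabla\phi(\nabla d)\le-1 .
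\]
Since $f(s)\le2M+\kappa s$, we have $b'\ge M/\kappa$. So $b(M/L)\ge2nM^2$ for small $\kappa$, and $u\le b\circ d$ in the collar by comparison. As $b$ is concave, $u\le b'(0)\,d$ in all of $\Omega$.

Comparing $u(\cdot+z)$ with $u+b'(0)\phi^\circ(z)$ in $\Omega\cap(\Omega-z)$, we deduce that $\phi(\nabla u)\le b'(0)$. This means that $q\le4M$.
\end{proof}

From now on $\kappa$ is chosen as in Lemma~\ref{lem:flux}. The next inequality contains no ellipticity constant.

\begin{lemma}\label{lem:bochner}
For every bounded, nonnegative and nondecreasing $\Psi\in C^1(\R)$,
\begin{equation}\label{eq:bochner}
0\le\int_\Omega\Psi'(\Pi)\frac{(Z\cdot\nabla\Pi)^2}{Z\cdot\nabla u}\le\int\Psi(\Pi)\Bigl(\frac{n-1}n\,q-Hq^2\Bigr)d\mu_\Omega .
\end{equation}
\end{lemma}

\begin{proof}
The field $Z$ belongs to $W^{1,2}(\Omega)\cap L^\infty$ and is smooth near $\partial\Omega$. Since $\dv Z=-1$, the set $\{Z=0\}=\{\nabla u=0\}$ is negligible. Let $Y=(\nabla Z)Z+Z/n\in L^2$. By mollification,
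\[
\dv Y=\tr\bigl((\nabla Z)^2\bigr)-\frac1n
\]
in the sense of distributions. Write $\mathcal A=\nabla^2\mathcal G(\nabla u)$. The matrix $\nabla Z=\mathcal A\nabla^2u$ has real eigenvalues, whose sum is $-1$. Therefore $\dv Y\ge0$.

Let $\sigma=sf'(s)/f(s)>0$, evaluated at $s=\phi(\nabla u)$. By homogeneity $\mathcal A\nabla u=\sigma Z$, and differentiation gives $\nabla\Pi=\sigma\nabla^2u\,Z+\nabla u/n$. Hence $\mathcal A\nabla\Pi=\sigma Y$. The Cauchy--Schwarz inequality for $\mathcal A$ yields
\[
Y\cdot\nabla\Pi=\frac{\mathcal A\nabla\Pi\cdot\nabla\Pi}\sigma\ge\frac{(\mathcal A\nabla u\cdot\nabla\Pi)^2}{\sigma\,\mathcal A\nabla u\cdot\nabla u}=\frac{(Z\cdot\nabla\Pi)^2}{Z\cdot\nabla u}.
\]

Near $\partial\Omega$ write $Z=-qT$ with $T=\nabla\phi(-\nabla u)$. On $\partial\Omega$ we have $T\cdot\nu=\phi(\nu)$ and $\dv T=H$. Also $\nu\cdot(\nabla T)T=0$, because $\nabla^2\phi(\nu)\nu=0$. The equation gives $T\cdot\nabla q=1-qH$, so that
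\[
Y\cdot\nu=\Bigl(q(1-qH)-\frac qn\Bigr)\phi(\nu).
\]
Since $\Psi(\Pi)\in W^{1,2}\cap L^\infty$, we may apply the divergence theorem to $\Psi(\Pi)Y$, and \eqref{eq:bochner} follows.
\end{proof}

\subsection{Rigidity}
For a smooth norm, a smooth bounded set $\Omega$ and $\lambda\in\R$, we define
\[
\df(\Omega,\lambda)=\int(\lambda-H)^+d\mu_\Omega+\sup_{\|X\|_{C^1}\le1}\Bigl|\mathcal V_\Omega(X)-\lambda\int_\Omega\dv X\Bigr| .
\]
Clearly $\df(\Omega,\lambda)\le C\int_{\partial\Omega}|H-\lambda|\,d\HH^{n-1}$. We return to an arbitrary norm $\phi$.

\begin{theorem}\label{thm:alex}
Let $\phi_j\to\phi$ be smooth norms. Let $\Omega_j$ be bounded open sets with smooth boundary, with $|\Omega_j|\to m$ and $P_j(\Omega_j)\le C$. Assume that $\df(\Omega_j,\lambda_j)\to0$ for some $\lambda_j\in\R$, the deficit being computed with $\phi_j$.

Then, along a subsequence, there are $N\ge1$ and $U_j\in\W_N$ such that
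\[
|\Omega_j\triangle U_j|\to0,\qquad\lambda_j\to\frac{n-1}{R_N},\qquad\int\zeta_j\,d\mu_j\to p_N .
\]
Here $\mu_j$ is the perimeter measure of $\Omega_j$, and $\zeta_j$ is any cutoff for $U_j$.
\end{theorem}

\begin{proof}
We pass to subsequences without further mention. Let $\xi_\rho(x)=\xi_1(x/\rho)$, where $\xi_1\in C_c^\infty(B_2;[0,1])$ equals $1$ on $B_1$.

{\it First step: the multiplier.} Testing the deficit with the field of Lemma~\ref{lem:vol} shows that $\lambda_j$ is bounded, so $\lambda_j\to\lambda$. Let $E^i$ and $x^i_j$ be as in Lemma~\ref{lem:prof}. The translates of $\mu_j$ by $-x^i_j$ converge locally weakly$^*$ to a finite measure $\mu^i$, with $\mu^i(\R^n)\ge P(E^i)$.

Test the deficit with the translate of $x\,\xi_\rho(x)$, whose gradient is bounded independently of $\rho$. Letting $j\to\infty$ and then $\rho\to\infty$, we obtain $(n-1)\mu^i(\R^n)=n\lambda|E^i|$. Hence $\lambda>0$. With $R=(n-1)/\lambda$ and $\bar q=R/n$, this reads
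\begin{equation}\label{eq:mink}
\bar q\,\mu^i(\R^n)=|E^i|\qquad\text{for every }i.
\end{equation}
The Wulff inequality gives $R\le R_1$. We fix $M=3R_1/n\ge3\bar q$, and let $u_j,Z_j,q_j,\Pi_j$ be the functions of the previous subsection for $\Omega_j$ and $\phi_j$. By Lemma~\ref{lem:flux}, $u_j$ and $Z_j$ are uniformly bounded. So is $\int Z_j\cdot\nabla u_j=\int u_j$.

{\it Second step: the flux is almost constant.} We have
\begin{equation}\label{eq:split}
\frac{n-1}nq_j-H_jq_j^2=\lambda q_j(\bar q-q_j)+(\lambda-H_j)q_j^2,\qquad \int(\lambda-H_j)^+q_j^2\,d\mu_j\to0 .
\end{equation}
The second relation is where the bound on the flux is needed. On $\partial\Omega_j$, the condition $\Pi_j>\bar q^2/2$ is equivalent to $q_j>\bar q$. In \eqref{eq:bochner} we let $\Psi$ increase to the characteristic function of $(\bar q^2/2,\infty)$, and we find $\int(q_j-\bar q)^+d\mu_j\to0$.

By \eqref{eq:div},
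\begin{equation}\label{eq:mass}
\lim_{\rho\to\infty}\limsup_{j\to\infty}\Bigl|\int\xi_\rho(\cdot-x^i_j)\,q_j\,d\mu_j-|E^i|\Bigr|=0 .
\end{equation}
We write $|q_j-\bar q|=2(q_j-\bar q)^++(\bar q-q_j)$ and combine \eqref{eq:mass} with \eqref{eq:mink}. It follows that $\int_{B_\rho(x^i_j)}|q_j-\bar q|\,d\mu_j\to0$ for all $i$ and $\rho$.

The total mass of $q_j\mu_j$ is $|\Omega_j|\to\sum_i|E^i|$. By \eqref{eq:mass}, finitely many such balls carry all of this mass except an arbitrarily small part. Therefore
\begin{equation}\label{eq:qconst}
\int q_j\,|q_j-\bar q|\,d\mu_j\to0 .
\end{equation}

{\it Third step: $\Pi_j$ is almost constant.} Fix a small $\sigma>0$. Let $\Theta\in C^1(\R;[0,1])$ vanish at $\bar q^2/2$ and equal $1$ at distance at least $\sigma$ from this value. Apply \eqref{eq:bochner} with $\Psi'=(\Theta')^2$. By \eqref{eq:split} and \eqref{eq:qconst} the right-hand side is at most $o(1)$. The Cauchy--Schwarz inequality then gives $\int_{\Omega_j}|Z_j\cdot\nabla\Theta(\Pi_j)|\to0$.

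Multiplying $\dv Z_j=-1$ by $\Theta(\Pi_j)$ and by $u_j\Theta(\Pi_j)$, we get
\begin{align*}
\int_{\Omega_j}\Theta(\Pi_j)&=\int q_j\Theta(\Pi_j)\,d\mu_j+\int_{\Omega_j}Z_j\cdot\nabla\Theta(\Pi_j)\to0,\\
\int_{\Omega_j}\Theta(\Pi_j)\,Z_j\cdot\nabla u_j&=\int_{\Omega_j}u_j\Theta(\Pi_j)-\int_{\Omega_j}u_j\,Z_j\cdot\nabla\Theta(\Pi_j)\to0 .
\end{align*}
In the first line we used \eqref{eq:qconst} again.

So the integral of $1+Z_j\cdot\nabla u_j$ over $\Omega_j\cap\{|\Pi_j-\bar q^2/2|\ge\sigma\}$ tends to zero. The same holds for $\phi_j(\nabla u_j)$, which is at most $M+Z_j\cdot\nabla u_j/M$. On the rest of $\Omega_j$ we have $q_j<M$. There $q_j=\phi_j(\nabla u_j)$, $Z_j\cdot\nabla u_j=q_j^2$ and $\Pi_j=q_j^2/2+u_j/n$.

Set $w_j=\sqrt{(R^2-2nu_j)^+}$. Since $\sigma$ is arbitrary, we conclude that
\begin{equation}\label{eq:L1}
\int_{\Omega_j}\Bigl|Z_j\cdot\nabla u_j-\frac{R^2-2nu_j}{n^2}\Bigr|+\Bigl|\phi_j(\nabla u_j)-\frac{w_j}n\Bigr|+\Bigl|q_j-\frac{w_j}n\Bigr|\to0 .
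\end{equation}

{\it Fourth step: the profiles.} Fix $i$, write $E=E^i$, and translate by $-x^i_j$. Then $u_j\to u$ in $L^1_{\rm loc}$ and $Z_j\to Z$ weakly$^*$ in $L^\infty$, and both limits vanish outside $E$. By \eqref{eq:L1} and lower semicontinuity, $u$ is Lipschitz, $w=\sqrt{R^2-2nu}$ is well defined, and
\[
\phi(\nabla u)\le\frac wn,\qquad\phi^\circ(Z)\le\frac wn .
\]
Thus $w$ is $1$-Lipschitz with respect to $\phi^\circ$ and equals $R$ almost everywhere outside $E$. As $|E|<\infty$, it tends to $R$ at infinity.

Let $\xi\in C_c^\infty$, and let $\Xi\in C^1$ with $\Xi(0)=0$. Testing the equation with $\xi\,\Xi(u_j)$ and using \eqref{eq:L1}, we obtain
\begin{equation}\label{eq:limit}
\int\xi\,\Xi(u)=\frac1{n^2}\int_E\xi\,\Xi'(u)\,w^2+\int\Xi(u)\,Z\cdot\nabla\xi .
\end{equation}
Choose $\Xi(s)=(R^2-2ns)^k-R^{2k}$ and $\xi=\xi_\rho$, and let $\rho\to\infty$. We find $\int_Ew^{2k}=\frac n{n+2k}R^{2k}|E|$ for every integer $k\ge1$. These moments determine the distribution of $w$, so
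\begin{equation}\label{eq:distr}
|\{w<r\}|=|E|\,(r/R)^n\qquad\text{for }0<r\le R .
\end{equation}
Next take $\xi$ supported in $\{u>0\}$, and $\Xi=1$ near the values that $u$ takes on the support of $\xi$. Then \eqref{eq:limit} shows that $\dv Z=-1$ in $\{w<R\}$.

By \eqref{eq:distr}, $w$ has a zero $x_0$. Let $\varrho=\phi^\circ(\cdot-x_0)$, so that $w\le\varrho$. For $r<R$ we test $\dv Z=-1$ with $(r-\varrho)^+$:
\[
\frac{|W|r^{n+1}}{n+1}=\int(r-\varrho)^+\le\int_{\{\varrho<r\}}\phi^\circ(Z)\le\frac1n\int_{\{\varrho<r\}}w\le\frac1n\int_{\{\varrho<r\}}\varrho=\frac{|W|r^{n+1}}{n+1}.
\]
Hence $w=\varrho$ on $x_0+RW$, and this set is contained in $E$ up to a null set.

The shapes associated with two different zeros have disjoint interiors. Otherwise they would share a piece of the segment joining the centres, along which $w$ would be both increasing and decreasing. So $w$ has a finite number $N_i$ of zeros. For small $r$, by compactness, $\{w<r\}$ is contained in the union of these $N_i$ shapes, and therefore it has measure $N_i|W|r^n$. By \eqref{eq:distr}, $|E|=N_i|W|R^n$. Thus $E$ is the union of the shapes.

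{\it Fifth step: conclusion.} Each profile has volume at least $|W|R^n$, so there are finitely many. With $N=\sum_iN_i$ we have $R=R_N$. For large $j$ the set $U_j=\bigcup_i(x^i_j+E^i)$ belongs to $\W_N$, and $|\Omega_j\triangle U_j|\to0$.

In the limit, \eqref{eq:div} becomes $\dv Z=-\chi_{E^i}+\bar q\,\mu^i$. So $\mu^i$ is concentrated on the union of the closed shapes forming $E^i$. By \eqref{eq:mink} its mass is $N_iP(RW)$, which gives the last assertion.
\end{proof}

\section{The flat flow for an arbitrary surface tension}\label{sec:flow}

\subsection{Almost stationary sets}
The following statement mentions no curvature, and it is uniform in the time step.

\begin{proposition}\label{prop:stat}
For every $\delta>0$ there is $\eta>0$ with the following property. Let $h\in(0,1]$, and let $E$ be $(h,\eta)$-stationary with $||E|-m|\le\eta$ and $P(E)\le P_0$. Then there are $N\ge1$ and $U\in\W_N$ such that
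\[
|E\triangle U|\le\delta,\qquad\Bigl|\int\zeta\,d\mu_E-p_N\Bigr|\le\delta\quad\text{for every cutoff $\zeta$ for $U$.}
\]
In particular $p_N\le P_0+\delta$.
\end{proposition}

\begin{proof}
For small $\eta$ we shall construct a smooth norm $\tilde\phi$ with $|\tilde\phi-\phi|\le\eta\phi$, a smooth bounded set $\Omega$ and a number $\lambda$ such that
\begin{equation}\label{eq:goal}
|\Omega\triangle E|+\df(\Omega,\lambda)+\Bigl|\int\zeta\,d\tilde\mu_\Omega-\int\zeta\,d\mu_E\Bigr|\le C\sqrt\eta
\end{equation}
for all $1$-Lipschitz $\zeta:\R^n\to[0,1]$. The proposition then follows from Theorem~\ref{thm:alex}, arguing by contradiction along a sequence $\eta_j\to0$.

{\it First step.} Let $\gamma$ be a mollification of $\frac2h\sd_E+\sqrt\eta\,(1-2\chi_E)$, at a scale so small that $g=\gamma-\frac2h\sd_E$ satisfies $|g|\le2\sqrt\eta$. Let $F$ minimize \eqref{eq:step} with $a=2$, $v=|E|$ and $K=K_0/h$. By Lemma~\ref{lem:step}(iii), $|F|=|E|$.

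Take the scale of mollification and $\tilde\phi-\phi$ small enough, depending on $E$, $h$ and $\eta$. Then comparison with $E$ gives
\[
P(F)+\frac2hD(F,E)+\sqrt\eta\,|F\triangle E|\le P(E)+\eta h .
\]
Together with the stationarity of $E$, this yields
\[
D(F,E)\le2\eta h^2,\qquad|F\triangle E|\le4\sqrt\eta\,h,\qquad|P(F)-P(E)|\le C\eta h .
\]
Applying Lemma~\ref{lem:step}(v) to $\zeta$ and to $1-\zeta$, we obtain $|\int\zeta\,d\tilde\mu_F-\int\zeta\,d\mu_E|\le C\sqrt\eta$. Lemma~\ref{lem:step}(ii) with $\ell=\sqrt\eta\,h$ gives
\begin{equation}\label{eq:small}
\int|\gamma|\,d\tilde\mu_F\le C\sqrt\eta .
\end{equation}

{\it Second step.} The set $F$ minimizes $\tilde P(F)+\int_F\gamma$ at fixed volume. So there is a multiplier $\lambda$ such that, for every smooth field $X$,
\begin{equation}\label{eq:EL}
\tilde{\mathcal V}_F(X)=\int_{\partial^*F}(\lambda-\gamma)\,X\cdot\nu\,d\HH^{n-1}.
\end{equation}
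By Theorem~\ref{thm:reg} and Schauder theory, $\partial F\setminus\Sigma$ is smooth and has curvature $\lambda-\gamma$. If $\Sigma=\emptyset$, which is always the case for $n=2$, then $\Omega=F$ satisfies \eqref{eq:goal}.

{\it Third step.} We remove $\Sigma$, keeping $F$, $\tilde\phi$ and $\lambda$ fixed. Given $\sigma>0$, cover $\Sigma$ by finitely many balls $B_{r_i}(x_i)$ with $x_i\in\Sigma$ and $\sum_ir_i^{n-2}\le\sigma$. Let $\theta=\sum_i\xi_{r_i}(\cdot-x_i)$, with $\xi_\rho$ as in the proof of Theorem~\ref{thm:alex}. Then $\int|\nabla\theta|+|\nabla^2\theta|\le C\sigma$.

By the coarea formula and Sard's theorem there is $s\in(0,1)$ such that $V=\{\theta>s\}$ is smooth, $\partial V$ is transversal to $\partial F$, and the second fundamental form of $\partial V$ satisfies
\[
\int_{\partial V}(1+|\mathrm{II}|)\,d\HH^{n-1}\le C\sigma .
\]
The set $V$ contains $\Sigma$. Also $|V|+\mu_F(\overline V)\le C\sigma$ for small $\sigma$, by Lemma~\ref{lem:step}(i).

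The boundary of $F\setminus\overline V$ is smooth except along the compact edge $\partial F\cap\partial V$. Near the edge the set has the form $\{\rho_1>0,\ \rho_2>0\}$, for two smooth functions with independent gradients. Replace the quadrant in the plane $(\rho_1,\rho_2)$ by a smooth convex set which coincides with it outside a disc of radius $r$, and call $\Omega$ the resulting set. The new piece of boundary has area $O(r)$. By convexity its second fundamental form is bounded from below independently of $r$. Since $\nabla^2\tilde\phi\ge0$, the same is true of its curvature. Hence this piece contributes $O(r)$ to $\int(\lambda-H)^+d\tilde\mu_\Omega$.

Let $r\to0$ and then $\sigma\to0$. Then $|\Omega\triangle F|$ and the area of $\partial\Omega\triangle\partial F$ tend to zero, and so does the integral of $(\lambda-H)^+$ over $\partial\Omega\setminus\partial F$. Thus \eqref{eq:goal} follows from the first step, \eqref{eq:small} and \eqref{eq:EL}.
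\end{proof}

\subsection{Long-time behaviour}

\begin{example}
If $W$ is a cube, one cube is also a union of $2^n$ equal cubes, so $\W_1\subset\W_{2^n}$. Continuity in $L^1$ therefore cannot prevent the number of crystals from changing. This is why Proposition~\ref{prop:stat} also records the perimeter near $U$.
\end{example}

\begin{theorem}[Limit of the flow]\label{thm:flow}
Let $n\ge2$, let $\phi$ and $\|\cdot\|$ be arbitrary norms, and let $E_0$ be a bounded set of finite perimeter with $|E_0|=m>0$. Then flat flows exist. For each of them there is $N\ge1$, with $p_N\le P(E_0)$, such that
\[
\lim_{t\to\infty}\ \inf_{U\in\W_N}|E(t)\triangle U|=0 .
\]
In particular, if $P(E_0)<2^{1/n}p_1$, the flow converges to a single Wulff shape up to translations.
\end{theorem}

\begin{proof}
We take $P_0=P(E_0)$ and set
\[
J_k=P(E_k)+h^{-1/2}\bigl||E_k|-m\bigr|,\qquad D_k=D(E_{k+1},E_k),\qquad\Delta_k=|E_{k+1}\triangle E_k| .
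\]

{\it First step: existence.} By minimality $J_{k+1}+D_k/h\le J_k\le P_0$. So Lemma~\ref{lem:step} applies at every step, with $K=h^{-1/2}$, if $h$ is small. For $k\ge1$ and $\ell\le c\sqrt h$, Lemma~\ref{lem:step}(ii) gives $\Delta_k\le C\ell+D_k/\ell$. Since $D_k\le P_0h$, we deduce that $\Delta_k\le C\sqrt{D_k}$. Hence
\begin{equation}\label{eq:holder}
\sum_{i=k}^{k'-1}\Delta_i\le C\sqrt{(k'-k)h}\qquad\text{for }1\le k<k' .
\end{equation}
By Lemma~\ref{lem:step}(iv), the sets $E^h(t)$ stay in a bounded region for bounded $t$, uniformly in $h$. Flat flows therefore exist by the Arzel\`a--Ascoli theorem.

{\it Second step: good steps.} Fix a flat flow. By Helly's theorem we may assume that $J_{\lfloor t/h_j\rfloor}$ converges for every $t$ to a nonincreasing function $J(t)$. Let $\delta>0$ be small, and let $\eta\le\delta$ be given by Proposition~\ref{prop:stat}. Choose $t_0\ge1$ with $J(t_0)-J(\infty)\le\delta\eta/4$, and set $I_l=[t_0+l\delta,t_0+(l+1)\delta)$.

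For fixed $l$ and large $j$ there is a step $k$ with $kh_j\in I_l$ and $J_k-J_{k+1}\le\eta h_j$. If $|F|=|E_k|$, the minimality of $E_{k+1}$ gives
\[
P(E_k)\le P(F)+\frac1{h_j}D(F,E_k)+J_k-J_{k+1}.
\]
So $E_k$ is $(h_j,\eta)$-stationary, and also $||E_k|-m|\le P_0\sqrt{h_j}\le\eta$. Proposition~\ref{prop:stat} provides a number $N_l^j$ and a set $U^j_l\in\W_{N^j_l}$. The numbers $N_l^j$ are bounded. By a diagonal argument we may assume that, for each $l$, $N_l^j=N_l$ for large $j$. By \eqref{eq:holder},
\begin{equation}\label{eq:near}
\inf_{U\in\W_{N_l}}|E(t)\triangle U|\le C\sqrt\delta\qquad\text{for }t\in I_l .
\end{equation}

{\it Third step: the number of crystals does not increase.} Let $k<k'$ be the good steps for $I_l$ and $I_{l+1}$, and let $U,U'$ be the corresponding unions. By \eqref{eq:holder}, $|U\triangle U'|\le C\sqrt\delta$. The radii of the shapes are bounded from below, so for small $\delta$ each of $U,U'$ lies within distance $1$ of the other. Hence $\zeta=(1-\operatorname{dist}(\cdot,U\cup U'))^+$ is a cutoff for both.

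We sum Lemma~\ref{lem:step}(v) over the steps between $k$ and $k'$. Using \eqref{eq:holder}, $\Delta_i^2\le CD_i$ and $\sum_iD_i/h_j\le J_k-J_{k'}\le\delta$, we get
\[
p_{N_{l+1}}-\delta\le\int\zeta\,d\mu_{E_{k'}}\le\int\zeta\,d\mu_{E_k}+C\sqrt\delta\le p_{N_l}+C\sqrt\delta .
\]
The numbers $p_N$ are strictly increasing and only finitely many of them can occur. So $N_{l+1}\le N_l$ if $\delta$ is small.

Thus $N_l$ equals a constant $N(\delta)$ for large $l$, and $p_{N(\delta)}\le P_0+\delta$. Some value $N$ is taken along a sequence $\delta\to0$, and \eqref{eq:near} proves the theorem for this $N$.
\end{proof}

\section{The lattice case}\label{sec:lattice}

In this section $\phi(\nu)=\sum_i|\nu_i|$, so that $W$ is a cube. A \emph{lattice set} is a finite union of cells $\e i+[0,\e)^n$ with $i\in\ZZ^n$. Its perimeter is the nearest-neighbour ferromagnetic energy. Let $d^\e_E(x)$ be the distance from the centre of the cell containing $x$ to the nearest centre of a cell in the opposite phase. Then $0<d^\e_E\le d_E+C\e$. Given a lattice set $E_0$ and a time step $\tau\le1$, let $E_{k+1}$ minimize
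\begin{equation}\label{eq:lat}
P(F)+\frac1\tau\int_{F\triangle E_k}d^\e_{E_k}
\end{equation}
among lattice sets with the same number of cells as $E_0$.

Lemma~\ref{lem:vol} is not available on the lattice. As in \cite{CFS2}, we restore the number of particles by means of an incomplete layer.

\begin{lemma}\label{lem:layer}
Let $\e\le c$, and let $G$ be a lattice set with $m/4\le|G|\le4m$ and $P(G)\le C$. For every integer $b$ with $|b|\le c\,\e^{1-n}$ there is a lattice set $G'$ such that
\[
|G'|=|G|+b\e^n,\qquad P(G')\le P(G)+C\e,\qquad G'\triangle G\subset\{d_G\le C\e\}.
\]
\end{lemma}

\begin{proof}
Write $i=(i_1,i')$, and call $i_1$ the height and $i'$ the column. Let $t(i')$ be the number of changes of phase along the column $i'$, so that $\sum t\le C\e^{1-n}$.

By \eqref{eq:conc}, some unit cube contains a volume at least $c$ of $G$. Averaging over nested boxes, we find a box of columns $Q\subset\ZZ^{n-1}$, of side at most $C/\e$, which covers this cube and is such that the sum of $t$ over its boundary columns is at most $C\e^{2-n}$. Averaging over heights, we find a layer $\{i_1=k\}$ which has at least $c\,\e^{1-n}$ occupied cells in $Q$ and contains at most $C\e^{2-n}$ pairs of adjacent cells in opposite phases.

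Order $Q$ lexicographically, with $i_2$ as leading coordinate, and close the order cyclically. Let $b\neq0$, and let $I\subset Q$ be an interval which contains exactly $|b|$ occupied cells of the layer and starts and ends at occupied cells. In every column of $I$ we duplicate the cell at height $k$ if $b>0$, and delete it if $b<0$, shifting the cells above it by one place. The resulting set $G'$ has the required volume and satisfies the required inclusion.

No change of phase is created within a column. The pairs of adjacent columns which both belong to $I$ produce at most $C\e^{2-n}$ new faces in total. A column $i'\in I$ produces at most $t(i')$ new faces with each neighbour outside $I$. Such a column either lies on the boundary of $Q$, or has a coordinate $i_2$ within distance $1$ of that of an endpoint of $I$.

Choose the first endpoint uniformly among the occupied cells of the layer in $Q$. Then the second endpoint is uniformly distributed too, and each value of $i_2$ has probability at most $C\e$. So the expected number of new faces is at most $C\e^{2-n}$. Since each face has area $\e^{n-1}$, some choice of $I$ gives the claim.
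\end{proof}

\begin{theorem}[Pinned states]\label{thm:lattice}
For every $\delta>0$ there is $\eta>0$ with the following property. Let $\e\le\eta\tau$, and let $E_0$ be a lattice set with $||E_0|-m|\le\eta$ and $P(E_0)\le P_0$. Then the sequence $E_k$ is eventually equal to a set $E$, and $|E\triangle U|\le\delta$ for a union $U\in\W_N$ of equal cubes with $p_N\le P_0+\delta$.
\end{theorem}

\begin{proof}
Whenever $E_{k+1}\ne E_k$, the perimeter decreases by at least $\e^{n-1}$. So the sequence is eventually equal to a set $E$ which minimizes \eqref{eq:lat} with $E_k=E$. By Proposition~\ref{prop:stat}, it suffices to show that $E$ is $(h,\eta')$-stationary with $h=\tau/2$ and $\eta'=C\e/\tau$, when $\e/\tau$ is small.

Let $F$ minimize $P(F)+D(F,E)/h+\eta'|F\triangle E|$ among all sets of volume $|E|$. Such a set is provided by Lemma~\ref{lem:step}, with $g=\eta'(1-2\chi_E)$ and $K=K_0/h$. It is enough to check Definition~\ref{def:stat} for this $F$. Since $\e/h$ is small, Lemma~\ref{lem:step}(i),(ii) and a covering argument give
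\begin{equation}\label{eq:tube}
|\{d_F\le C\e\}|\le C\e,\qquad\int_{\{d_F\le C\e\}}d_E\le C\e\Bigl(\e+\int d_E\,d\mu_F\Bigr)\le C\e\Bigl(h+\frac{D(F,E)}h\Bigr).
\end{equation}

Averaging $\chi_F$ on the cells does not increase its total variation with respect to $\phi$. So some superlevel set $G$ of the average is a lattice set with $P(G)\le P(F)$ and $G\triangle F\subset\{d_F\le C\e\}$. In particular $||G|-|E||\le C\e$. A bounded number of applications of Lemma~\ref{lem:layer} gives a lattice set $G'$ with
\[
|G'|=|E|,\qquad P(G')\le P(F)+C\e,\qquad G'\triangle F\subset\{d_F\le C\e\}.
\]
By the minimality of $E$ and \eqref{eq:tube},
\[
P(E)\le P(G')+\frac1\tau\int_{G'\triangle E}(d_E+C\e)\le P(F)+\Bigl(\frac12+\frac{C\e}\tau\Bigr)\frac{D(F,E)}h+\frac{C\e}\tau\bigl(|F\triangle E|+h\bigr).
\]
The constants do not depend on $\eta'\le1$, and the claim follows.
\end{proof}

\end{document}
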